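# A dimension-free Hölder exponent for the gradient of p-harmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $p$-harmonic functions are $C^{1,\alpha}$ with an exponent $\alpha$ that does not depend on the dimension. For $p\ge2$ one can take $\alpha=c_0/(p-1)$, where $c_0$ is an absolute constant. Thus the $C^{p'}$ conjecture holds, in all dimensions and for all $p>2$, up to an absolute factor in the exponent. We deduce the sharp gradient regularity for the $p$-Poisson equation with source in weak $L^q$, for $n<q\le n/(1-c_0)$. We also prove the conjecture itself in every dimension for $2<p\le2.09$.

## 1. Introduction

Consider the equation
$$-\Delta_pu:=-\operatorname{div}(|\nabla u|^{p-2}\nabla u)=f\qquad\text{in }B_1\subset\mathbb R^n,\quad n\ge2. \tag{1}$$
Teixeira [T1] found the sharp Hölder exponent of $u$ for $f\in L^{q,\infty}$ (weak $L^q$), $n/p<q<n$. For $q>n$ and $p\ge2$, scaling predicts that $\nabla u$ is Hölder continuous with exponent $(1-n/q)/(p-1)$. The case $q=\infty$, $p>2$ is the *$C^{p'}$ conjecture*: a bounded source should give $u\in C^{1,1/(p-1)}_{\rm loc}$.

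Compactness methods reduce these questions to the homogeneous equation [T2, ATU2, AZ]. The obstacle is the number $\alpha_n(p)$, the supremum of those $\alpha<1$ for which all bounded $p$-harmonic functions satisfy
$$\|u\|_{C^{1,\alpha}(B_{1/2})}\le C(n,p,\alpha)\,\|u\|_{L^\infty(B_1)}. \tag{2}$$

### Previous results

- The classical theory [U, D, Le, To] gives $\alpha_n(p)>0$, with a lower bound depending on both $n$ and $p$.
- In the plane, Iwaniec and Manfredi [IM] found the optimal regularity of $p$-harmonic functions. Araújo, Teixeira and Urbano [ATU1] proved the conjecture, and Lindgren and Lindqvist [LiL] treated $L^q$ sources.
- Lee and Lee [LL] proved the conjecture for $2<p<2+\varepsilon_n$. Oh [O] showed that $\alpha_n(p)=\alpha_2(p)$ in a range of the same form. The size of these ranges is not explicit and depends on $n$.
- Ma, Wang and Zhu [MWZ] proved the conjecture for $p\ge p_0(n)$. Their proof requires $p$ to be large compared with $n$.
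- The conjecture has also been treated under axial symmetry [Ax]. For $p=\infty$, a $C^{1,\alpha}$ estimate with a non-explicit exponent depending on $n$ is given in [OAI].

To my knowledge, it was not known for any $p\ne2$ that $\inf_n\alpha_n(p)>0$.

### New results

**Theorem 1.** *For every $1<p<\infty$ there is $\delta(p)>0$ such that (2) holds with $\alpha=\delta(p)$ in every dimension. There is an absolute constant $c_0\in(0,1)$ such that one can take*
$$\delta(p)=\frac{c_0}{p-1}\qquad\text{for all }p\ge2 .$$

For $p\ge2$, the number $p-1$ is the ellipticity ratio of the equation. For general linear equations in dimension $n\ge3$, the De Giorgi–Nash–Moser exponent has no lower bound that is polynomial in this ratio [G].

**Theorem 2.** *Let $n\ge2$, $p\ge2$, $n<q\le\infty$, and*
$$\beta=\frac{\min\{1-n/q,\ c_0\}}{p-1}.$$
*Every bounded weak solution of (1) with $f\in L^{q,\infty}(B_1)$ satisfies*
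$$\|u\|_{C^{1,\beta}(B_{1/2})}\le C\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^{q,\infty}(B_1)}^{1/(p-1)}\Big), \tag{3}$$
*where $C=C(n,p,q)$ and $L^{\infty,\infty}=L^\infty$. The exponent is sharp for $q\le n/(1-c_0)$.*

**Theorem 3.** *Let $2<p\le2.09$. For every $n\ge2$ and $n<q\le\infty$, estimate (3) holds with the sharp exponent $\beta=(1-n/q)/(p-1)$. In particular, the $C^{p'}$ conjecture holds for these $p$ in every dimension.*

I do not prove the full conjecture, which asks for $c_0=1$ in Theorem 2 when $p>2$. The constant $c_0$ obtained here is effective but small.

### Method

We apply the maximum principle to a two-point function of the form
$$\frac{|\nabla u(x_1)|\,|\nabla u(x_2)|\,|\nu(x_1)-\nu(x_2)|^{2-\lambda}}{(\text{distance})^{4\delta}},\qquad \nu=\frac{\nabla u}{|\nabla u|}.$$
The numerator produces a positive term that controls the Hessians of $u$ at both points. In measuring the distance, each point is allowed to slide along its own normal line. This makes the operator isotropic, up to errors of size $p-1$ times the Hessian term. Balancing the two gives $\delta\sim1/(p-1)$.

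The doubling of variables follows Ishii and Lions [IL], and the reflections are those of Lindvall and Rogers [LR]. The product form was suggested by the Alt–Caffarelli–Friedman formula [ACF]. Theorem 3 comes from a separate Cordes-type argument in Gaussian space.

### Classical facts used

**(F1)** If $u$ is a bounded weak solution of (1) with $f\in L^{\bar q}$, $\bar q>n$, then
$$\|u\|_{C^{1,\tau}(B_{3/4})}\le C\big(\|u\|_{L^\infty}+\|f\|_{L^{\bar q}}^{1/(p-1)}\big),$$
where $\tau>0$ and $C$ depend on $n,p,\bar q$ [D, To, Lb].

**(F2)** Let $u\in W^{1,p}(B_2)$ be $p$-harmonic. Let $u_\mu$ minimize $\int_{B_2}(\mu^2+|\nabla v|^2)^{p/2}$ among functions with the boundary values of $u$. Then $u_\mu\in C^\infty(B_2)$, and $u_\mu\to u$ in $C^1_{\rm loc}(B_2)$ as $\mu\downarrow0$ [D, Le, To].

**(F3)** For $1<p<3$, $p$-harmonic functions belong to $W^{2,2}_{\rm loc}$ and satisfy [MW, DPZZ]
$$\int_{B_R}|D^2u|^2\le C_{n,p}R^{-2}\int_{B_{2R}}|\nabla u|^2 .$$

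## 2. The two-point estimate

In this section $C$ denotes an absolute constant, and any dependence on $n$ or $p$ is shown by a subscript. For a matrix $A$, we write $|A|$ for the Hilbert–Schmidt norm, $\|A\|$ for the operator norm, and $A[v]=v\cdot Av$.

**Proposition 4.** *For each $1<p<\infty$ there is $\delta=\delta(p)\in(0,\frac14)$, equal to $c_0/(p-1)$ when $p\ge2$, with the following property. Let $u$ be smooth and $p$-harmonic, without critical points, near $\overline B_1\subset\mathbb R^n$. Then for $x_1,x_2\in B_{1/2}$,*
$$|\nabla u(x_1)||\nabla u(x_2)|-\nabla u(x_1)\cdot\nabla u(x_2)\le C_{n,p}\|\nabla u\|_{L^\infty(B_1)}^2|x_1-x_2|^{4\delta}. \tag{4}$$

### 2.1. The differentiated equation

Put $\varepsilon=p-2$, $\rho=|\nabla u|$, $\nu=\nabla u/\rho$, $w=\log\rho$, and
$$a=I+\varepsilon\,\nu\otimes\nu,\qquad \sigma=a^{1/2},\qquad b=(D\nu)\nu,\qquad M=(D\nu)\sigma,\qquad h=\sigma\nabla w .$$
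The equation reads $a:D^2u=0$. Since $D\nu=\rho^{-1}(I-\nu\otimes\nu)D^2u$, we have $(D^2u\,\nu)\cdot\partial_k\nu=b\cdot\nabla u_k$. Differentiating the equation therefore gives
$$L(\nabla u)=0,\qquad L:=a:D^2+2\varepsilon\, b\cdot\nabla .$$
Writing $\nabla u=e^w\nu$, this becomes
$$(Lw+|h|^2)\nu+2Mh+L\nu=0 .$$
Because $|\nu|=1$, we have $M^T\nu=0$ and $\nu\cdot L\nu=-|M|^2$. Hence
$$Lw=|M|^2-|h|^2,\qquad L\nu=-|M|^2\nu-2Mh. \tag{5}$$

### 2.2. Couplings

We work with functions of $(x_1,x_2,s)\in \overline B_1\times \overline B_1\times\mathbb R^m$, where $s$ is an auxiliary variable and $m\in\{1,2\}$. A subscript $i$ on $\rho,\nu,w,a,\sigma,b,M,h$ means evaluation at $x_i$. Set
$$N=\nu_1-\nu_2,\qquad H^2=\sum_{i=1}^2\big(|M_i|^2+|h_i|^2\big).$$

Fix a point $(x_1,x_2,s)$. A *coupling* at this point is a square-integrable random vector $\zeta=(\dot x_1,\dot x_2,\dot s)$ such that
$$\mathbb E[\dot x_i\otimes\dot x_i]=a_i,\qquad i=1,2 .$$
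A mixture of couplings is again a coupling. For a smooth function $F$, let $\dot F$ be its derivative in the direction $\zeta$, and put
$$\mathcal AF=\mathbb E\,D^2F[\zeta]+2\varepsilon\sum_i b_i\cdot\nabla_{x_i}F .$$
The following properties are immediate.

- At an interior maximum of $F$ we have $\mathcal AF\le0$.
- If $F$ depends only on $x_i$, then $\mathcal AF=LF$. Also $\mathcal As=0$ and $\mathbb E|\dot\nu_i|^2=|M_i|^2$.
- The chain rule is $\mathcal A\,\phi(F)=\nabla\phi\cdot\mathcal AF+\mathbb E\,D^2\phi[\dot F]$.

Suppose $N\ne0$, and put $\psi=\log|N|$ and $g_i=\sigma_i\nabla_{x_i}\psi$. Every coupling satisfies $\mathbb E\dot\psi^2\le(|g_1|+|g_2|)^2$. We call a coupling *opposing* if
$$\mathbb E\dot\psi^2=(|g_1|-|g_2|)^2 .$$
We call it *$\lambda$-admissible* if it is a mixture of an arbitrary coupling, with weight $1-\lambda$, and an opposing coupling, with weight $\lambda$.

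### 2.3. The numerator

**Lemma 5.** *Let $0<\lambda\le\frac12$ and $\Phi=\rho_1\rho_2|N|^{2-\lambda}$. At a point where $N\neq0$, every $\lambda$-admissible coupling satisfies*
$$\mathcal A\log\Phi\ge\frac\lambda8H^2-2\sum_i|\sigma_i\nabla_{x_i}\log\Phi|^2 .$$

*Proof.* We have
$$N\cdot\nu_1=-N\cdot\nu_2=\tfrac12|N|^2,\qquad g_1=\frac{M_1^TN}{|N|^2},\qquad g_2=-\frac{M_2^TN}{|N|^2}.$$
The Hessian of $\log|\cdot|$ at $N$ is bounded below by $-N\otimes N/|N|^4$. The chain rule and (5) give
$$\mathcal A\psi\ge-\frac12\sum_i|M_i|^2-2\sum_i g_i\cdot h_i-\mathbb E\dot\psi^2 .$$
By admissibility,
$$\mathbb E\dot\psi^2\le|g_1|^2+|g_2|^2+2(1-2\lambda)|g_1||g_2|\le(2-2\lambda)\sum_i|g_i|^2 .$$
Put $\gamma=2-\lambda$ and $k_i=h_i+\gamma g_i=\sigma_i\nabla_{x_i}\log\Phi$. Using (5) again,
$$\begin{aligned}
\mathcal A\log\Phi&\ge\sum_i\Big(\frac\lambda2|M_i|^2-|h_i|^2-2\gamma\, g_i\cdot h_i-\gamma(2-2\lambda)|g_i|^2\Big)\\
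&=\sum_i\Big(\frac\lambda2|M_i|^2+\gamma\lambda|g_i|^2-|k_i|^2\Big).
\end{aligned}$$
The lemma follows because $\gamma\ge1$ and $|h_i|^2\le2|k_i|^2+8|g_i|^2$. ∎

### 2.4. The distance

Let $W=(Y,t)\ne0$, where $Y$ lies in a Euclidean space of any dimension and $t\in\mathbb R$. Put
$$r=|Y|,\qquad d=|W|,\qquad P=r^4+4r^2t^2+t^4,\qquad \ell(W)=\log P .$$
Then $d^4\le P\le\frac32d^4$. Direct differentiation gives
$$|\nabla\ell|\le C/d,\qquad\|D^2\ell\|\le C/d^2, \tag{6}$$
with $C$ independent of the dimension. Moreover,
$$\ell_{tt}=\frac{8r^6-20r^4t^2-8r^2t^4-4t^6}{P^2},$$
and $\ell_{rr}$ is obtained by exchanging $r$ and $t$.

If $|t|\ge r$, then $\ell_{tt}\le-4t^6/P^2$. If $r\ge|t|$, then $\ell_{rr}\le-4r^6/P^2$ and $\ell_{tt}\le8r^6/P^2$. Consequently
$$\begin{aligned}
&\ell_{tt}\le-\tfrac29d^{-2}&&\text{if }|t|\ge r,\\
&\ell_{rr}\le-\tfrac29d^{-2}\ \text{ and }\ \ell_{tt}\le-2\ell_{rr}&&\text{if }r\ge|t| .
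\end{aligned} \tag{7}$$

**Lemma 6.** *There are constants $\lambda\in(0,\frac12]$, $\kappa>0$ and $\Lambda\ge1$, depending only on $p$, and a smooth map $W(x_1,x_2,s)$, such that the following hold with $d=|W|$.*

*(a) We have $|x_1-x_2|+|s|\le C_p\,d$. When $s=0$, $P(W)=|x_1-x_2|^4$.*

*(b) Where $d>0$,*
$$\sum_i|\sigma_i\nabla_{x_i}\ell(W)|^2\le\Lambda(d^{-2}+H^2).$$

*(c) At each point where $N\ne0$, there is a $\lambda$-admissible coupling with*
$$\mathcal A\,\ell(W)\le-\kappa d^{-2}+\Lambda H^2 .$$

*For $p\ge2$, the constants $\lambda$ and $\kappa$ are absolute and $\Lambda=C(p-1)$.*

*Proof.* We begin with two remarks that apply to both cases below.

First, if $\dot W=W_0+W_1$, then the chain rule and (6) give
$$\mathcal A\,\ell(W)\le\mathbb E\,D^2\ell[W_0]+\frac C{d^2}\Big(\sqrt{\mathbb E|W_0|^2\,\mathbb E|W_1|^2}+\mathbb E|W_1|^2\Big)+\frac Cd|\mathcal AW|. \tag{8}$$

Second, we will construct couplings $\zeta_R$ in which $\dot x_1$ is a fixed linear image of a standard Gaussian vector $V$, and $\dot x_2$ is a fixed linear image of $RV$. Here $R$ is the identity or a reflection $I-2e\otimes e$, $|e|=1$. For such couplings
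$$\dot\psi=G_1\cdot V+G_2\cdot RV,$$
where $G_1,G_2$ do not depend on $R$ and $|G_i|=|g_i|$. We can choose $R$ so that $G_1\cdot RG_2=-|G_1||G_2|$. Thus one of the couplings $\zeta_R$ is opposing.

**Case $p\ge2$.** Let $s=(s_1,s_2)$, and define $W=(Y,t)$ by
$$y_i=\big(x_i-\sqrt\varepsilon\,s_i\nu_i,\ s_i\big)\in\mathbb R^{n+1},\qquad Y=y_1-y_2,\qquad t=\frac{s_1+s_2}2 .$$
Then $|s_i|\le2d$, and (a) follows. Also
$$\|(D_{x_i}W)\sigma_i\|\le\sqrt{p-1}+2\sqrt\varepsilon\,dH .$$
Together with (6), this gives (b) with $\Lambda=C(p-1)$.

To prove (c), let $V$ be a standard Gaussian vector in $\mathbb R^{n+1}$. Put $V_1=V$ and $V_2=RV$, and write $V_i=(V_i',V_i'')\in\mathbb R^n\times\mathbb R$. Define $\zeta_R$ by
$$\dot x_i=V_i'+\sqrt\varepsilon\,V_i''\nu_i,\qquad\dot s_i=V_i'' .$$
This is a coupling, and
$$\dot y_i=V_i-\sqrt\varepsilon\,s_i(\dot\nu_i,0).$$
We have $\mathcal Ax_i=2\varepsilon b_i$ and $\mathbb E[\dot s_i\dot\nu_i]=\sqrt\varepsilon\,b_i$. The two terms containing $b_i$ therefore cancel in $\mathcal Ay_i$, leaving
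$$\mathcal Ay_i=-\sqrt\varepsilon\,s_i(L\nu_i,0).$$
It follows that $\dot W=W_0+W_1$, where
$$W_0=\Big(V-RV,\ \tfrac12(V+RV)''\Big)$$
and, using (5),
$$\mathbb E|W_0|^2\le5,\qquad\mathbb E|W_1|^2\le C\varepsilon\,d^2H^2,\qquad|\mathcal AW|\le C\sqrt\varepsilon\,dH^2. \tag{9}$$
The first bound is independent of $n$ because $I-R$ has rank at most one.

If $|t|\ge r$, take $R=I$. Then $\mathbb E\,D^2\ell[W_0]=\ell_{tt}$.

If $r>|t|$, take the reflection with $e=Y/r$. The vectors $V-RV=2(e\cdot V)e$ and $V+RV$ are independent, so
$$\mathbb E\,D^2\ell[W_0]=4\ell_{rr}+(1-e_{n+1}^2)\,\ell_{tt}\le2\ell_{rr}.$$

In either case, (7) gives $\mathbb E\,D^2\ell[W_0]\le-\frac29d^{-2}$. Mix this coupling with an opposing $\zeta_R$, giving the latter weight $\lambda$. The bounds (9) persist. For a small absolute constant $\lambda$, (6) gives
$$\mathbb E\,D^2\ell[W_0]\le\Big(-\tfrac29(1-\lambda)+C\lambda\Big)d^{-2}\le-\tfrac19d^{-2}.$$
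By (8), (9) and Young's inequality,
$$\mathcal A\,\ell(W)\le-\frac1{9d^2}+\frac{C\sqrt\varepsilon\,H}d+C(\varepsilon+\sqrt\varepsilon)H^2\le-\frac1{10d^2}+C(p-1)H^2 .$$
This proves (c).

**Case $1<p<2$.** Let $s\in\mathbb R$ and
$$W=(x_1-x_2-sN,\ \mu s),$$
where $\mu=\mu(p)\in(0,1]$ is chosen below. Properties (a) and (b) follow as before. For any coupling,
$$\dot W=W_0+W_1,\qquad W_0=(\dot x_1-\dot x_2-\dot sN,\ \mu\dot s),\qquad W_1=(-s\dot N,0),$$
and
$$\mathcal AW=\Big(2\varepsilon(b_1-b_2)-2\,\mathbb E[\dot s\dot N]-s(L\nu_1-L\nu_2),\ 0\Big).$$
Thus $\mathbb E|W_1|^2\le C_pd^2H^2$. If $\mathbb E|W_0|^2\le C_p$, then also $|\mathcal AW|\le C_p(H+dH^2)$. By (8), it suffices to find a $\lambda$-admissible coupling such that, for some $c_p>0$,
$$\mathbb E|W_0|^2\le C_p,\qquad\mathbb E\,D^2\ell[W_0]\le-c_p\,d^{-2}. \tag{10}$$

Put
$$\bar\nu=\frac{\nu_1+\nu_2}2,\qquad z=\frac{\varepsilon\bar\nu}{1+\varepsilon|\bar\nu|^2},\qquad Tv=v-(z\cdot v)N .$$
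Since $\bar\nu\cdot N=0$ and $\nu_1=\bar\nu+N/2$, we have $a_1z=\varepsilon\bar\nu+\frac12a_1[z]N$. Hence
$$Ta_1T^T=a_1-\varepsilon(N\otimes\bar\nu+\bar\nu\otimes N)=a_2 .$$
For a standard Gaussian vector $V$ in $\mathbb R^n$, the formulas
$$\dot x_1=\sigma_1V,\qquad\dot x_2=T\sigma_1RV,\qquad\dot s=z\cdot\sigma_1RV$$
therefore define a coupling $\zeta_R$. It satisfies
$$W_0=\big(\sigma_1(V-RV),\ \mu\dot s\big),\qquad \mathbb E\dot s^2\le(p-1)^{-2}.$$

If $r>|t|$, take the reflection with $e$ parallel to $\sigma_1^{-1}Y$. The first component of $W_0$ is then parallel to $Y$, with second moment in $[4(p-1),4]$. So
$$\mathbb E\,D^2\ell[W_0]\le4(p-1)\ell_{rr}+C(p-1)^{-2}\mu\,d^{-2}.$$
Fix $\mu$ so small that, by (7), this gives (10).

If $|t|\ge r$, put $\eta=N/|N|$ and consider
$$\dot x_1=\sigma_1V,\qquad\dot x_2=(I-2\eta\otimes\eta)\dot x_1,\qquad\dot s=2\,\eta\cdot\dot x_1/|N| .$$
This is a coupling because $I-2\eta\otimes\eta$ maps $\nu_1$ to $\nu_2$. Give it weight $|N|^2/4$, and give $\zeta_I$ the remaining weight. The mixture has $W_0=(0,\mu\dot s)$ and $p-1\le\mathbb E\dot s^2\le C_p$. Again (7) gives (10).

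In either case, mix with an opposing $\zeta_R$ of sufficiently small weight $\lambda=\lambda(p)$. By (6), the bounds (10) persist with a smaller $c_p$. ∎

### 2.5. Proof of Proposition 4

Take $\lambda,\kappa,\Lambda$ and $W$ from Lemma 6, and put
$$\delta=\frac{\min\{\lambda,\kappa\}}{32\Lambda}.$$
For $p\ge2$ this equals $c_0/(p-1)$, with $c_0$ absolute. Let $\chi_i=1-|x_i|^2$, and define
$$\Psi=\chi_1\chi_2\,\Phi\,e^{-\delta\ell(W)}\qquad\text{on }\overline B_1\times\overline B_1\times\mathbb R^m .$$

The field $\nu$ is Lipschitz on $\overline B_1$, and $2-\lambda>4\delta$. By Lemma 6(a), $\Psi$ extends continuously by zero to $\{d=0\}$ and tends to zero as $|s|\to\infty$. Hence it attains its maximum. If the maximum is zero, then $\nu$ is constant and (4) is trivial. Otherwise it is attained at an interior point where $N\neq0$ and $d>0$.

At this point, use the coupling of Lemma 6(c), and put $\chi_*=\min\{\chi_1,\chi_2\}$. Since $\nabla_{x_i}\log\Psi=0$, Lemma 6(b) gives
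$$2\sum_i|\sigma_i\nabla_{x_i}\log\Phi|^2\le4\delta^2\Lambda(d^{-2}+H^2)+C_{n,p}\chi_*^{-2}.$$
Since $|b_i|\le C_pH$, Young's inequality gives
$$\mathcal A(\log\chi_1+\log\chi_2)\ge-\frac\lambda{16}H^2-C_{n,p}\chi_*^{-2}.$$
Combining these bounds with Lemmas 5 and 6(c), we obtain
$$0\ge\mathcal A\log\Psi\ge\Big(\frac\lambda{16}-\delta\Lambda-4\delta^2\Lambda\Big)H^2+\frac{\delta\kappa-4\delta^2\Lambda}{d^2}-\frac{C_{n,p}}{\chi_*^2}.$$
By the choice of $\delta$, the coefficient of $H^2$ is nonnegative and $\delta\kappa-4\delta^2\Lambda\ge\delta\kappa/2$. Therefore $\chi_*\le C_{n,p}\,d$.

Since $\chi_1\chi_2\le\chi_*^{4\delta}$ and $e^{-\delta\ell}\le d^{-4\delta}$, it follows that
$$\max\Psi\le C_{n,p}\|\nabla u\|_{L^\infty(B_1)}^2 .$$
Evaluating $\Psi$ at $s=0$ and $x_1,x_2\in B_{1/2}$ gives
$$\Phi\le C_{n,p}\|\nabla u\|_{L^\infty(B_1)}^2|x_1-x_2|^{4\delta}.$$
The left side of (4) equals $\frac12\rho_1\rho_2|N|^2\le\Phi$. This proves (4). ∎

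### 2.6. A Liouville theorem

For given $n$ and $p$, say that $(\mathrm L_\beta)$ holds if every $p$-harmonic function on $\mathbb R^n$ with $|\nabla u(x)|=O(|x|^\beta)$ at infinity is affine.

**Proposition 7.** *For all $n\ge2$ and $1<p<\infty$, property $(\mathrm L_{\delta(p)})$ holds.*

*Proof.* First, (4) holds for every $p$-harmonic $u\in W^{1,p}(B_2)$. Indeed, take $u_\mu$ from (F2). The function $u_\mu(x)+\mu x_{n+1}$ is smooth and $p$-harmonic in $B_2\times\mathbb R$, and it has no critical points. Apply Proposition 4 in dimension $n+1$, where the exponent is the same, and let $\mu\downarrow0$.

Now let $u$ be entire with $|\nabla u(x)|=O(|x|^\delta)$. Fix $x_1,x_2$, and apply (4) to $u(Rx)/R$ at the points $x_i/R$. The right side is $O(R^{2\delta-4\delta})$, which tends to zero as $R\to\infty$. Hence
$$|\nabla u(x_1)||\nabla u(x_2)|=\nabla u(x_1)\cdot\nabla u(x_2)\qquad\text{for all }x_1,x_2 .$$
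All values of $\nabla u$ lie on one ray, so $u$ is a function of one linear coordinate. A $p$-harmonic function of one variable is affine. ∎

## 3. A Gaussian monotonicity formula

**Proposition 8.** *For all $n\ge2$ and $2<p\le2.09$, property $(\mathrm L_{1/(p-1)})$ holds.*

*Proof.* Let $u$ be entire and $p$-harmonic, with $|\nabla u(x)|=O(|x|^{1/(p-1)})$. Put $\varepsilon=p-2$. In this proof, $\mathbb E$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to the standard Gaussian measure on $\mathbb R^n$. By (F3), all integrals below converge. Define
$$\mathcal V(r)=\mathbb E\,\big|\nabla u(rx)-\mathbb E\nabla u(rx)\big|^2 .$$
We show that $r\mathcal V'\ge2\beta\,\mathcal V$ for some $\beta>1/(p-1)$.

**Step 1: the derivative of $\mathcal V$.** Fix $r>0$. Subtract an affine function from $u(rx)/r$ to obtain $v$ with $\mathbb Ev=0$ and $\mathbb E\nabla v=0$. Then
$$\Delta v=-\varepsilon\,D^2v[\nu]\quad\text{a.e.}$$
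for a measurable unit vector field $\nu$. On the critical set of $u(r\,\cdot)$ we may choose $\nu$ arbitrarily, because $D^2v=0$ a.e. there.

Put $F=x\cdot\nabla v-\Delta v$. We have $\mathcal V(r)=\mathbb E|\nabla v|^2$. Two Gaussian integrations by parts, justified by mollification, give
$$\frac r2\mathcal V'(r)=\mathbb E[\nabla v\cdot D^2v\,x]=\mathbb E|D^2v|^2+\langle\Delta v,F\rangle. \tag{11}$$

**Step 2: Hermite expansion.** Write $v=\sum_{k\ge2}v_k$, where $v_k$ is the Hermite component of degree $k$. Then
$$F=\sum kv_k,\qquad\mathbb E|\nabla v|^2=\sum k\|v_k\|_2^2,\qquad\mathbb E|D^2v|^2=\sum k(k-1)\|v_k\|_2^2 .$$
Let $A=\mathbb ED^2v=D^2v_2$, and define $J,K\ge0$ by
$$J^2=\mathbb E|D^2v-A|^2=\sum_{k\ge3}k(k-1)\|v_k\|_2^2,\qquad K^2=|A|^2+\tfrac34J^2 .$$
For $k\ge3$ we have $k\le\frac12k(k-1)$ and $k^2\le\frac32k(k-1)$. Hence
$$\mathbb E|D^2v|^2=K^2+\tfrac14J^2,\qquad\mathbb E|\nabla v|^2\le K^2-\tfrac14J^2,\qquad\|F\|_2^2\le2K^2. \tag{12}$$

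**Step 3: the error term.** Choose coordinates in which $A$ is diagonal, with largest eigenvalue $A_{11}$ and smallest eigenvalue $A_{22}$. Then
$$A[\nu]=\frac{A_{11}+A_{22}}2+\frac{A_{11}-A_{22}}2\,\varphi$$
for some function $\varphi$ with $|\varphi|\le1$.

The function $S=(x_1^2-x_2^2)/2$ is a product of two independent standard Gaussians. So $\|S\|_2=1$ and $\mathbb E|S|=2/\pi$. Since $2v_2=A[x]-\operatorname{tr}A$, we also have $\langle F,S\rangle=A_{11}-A_{22}$.

The largest eigenvalue of $S\otimes\varphi+\varphi\otimes S$ is $\|S\|_2\|\varphi\|_2+\langle S,\varphi\rangle$ (Buzano's inequality). This is at most $1+2/\pi$. Using $\mathbb EF=0$ and (12), we find
$$\langle A[\nu],F\rangle=\tfrac12\langle F,S\rangle\langle F,\varphi\rangle\le\tfrac14\Big(1+\frac2\pi\Big)\|F\|_2^2\le\theta K^2,\qquad\theta:=\frac12+\frac1\pi .$$
By Cauchy–Schwarz,
$$\big\langle(D^2v-A)[\nu],F\big\rangle\le\sqrt2\,JK .$$

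**Step 4: conclusion.** For $\beta>0$, these bounds together with (11) and (12) give
$$\frac r2\mathcal V'-\beta\,\mathcal V\ge(1-\beta-\theta\varepsilon)K^2-\sqrt2\,\varepsilon JK+\frac{1+\beta}4J^2 .$$
The right side is nonnegative if
$$(1+\beta)(1-\beta-\theta\varepsilon)\ge2\varepsilon^2. \tag{13}$$
For $\beta=1/(1+\varepsilon)$, condition (13) reads $(1+\beta)(\beta-\theta)\ge2\varepsilon$. When $0<\varepsilon\le0.09$, we have $\beta>0.917$ and $\theta<0.819$, so
$$(1+\beta)(\beta-\theta)>1.917\cdot0.098>0.18\ge2\varepsilon .$$
The inequality is strict, so (13) also holds for some $\beta>1/(p-1)$.

For this $\beta$, the function $r^{-2\beta}\mathcal V(r)$ is nondecreasing. By the growth assumption, it tends to zero as $r\to\infty$. Hence $\mathcal V\equiv0$, and $u$ is affine. ∎

## 4. From Liouville theorems to regularity

The last step is a standard blow-up argument; compare [T2, ATU2, AZ, MWZ]. We include it to cover weak Lebesgue sources.

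**Proposition 9.** *Let $0<\beta<1$ and $n<q\le\infty$, and assume $(\mathrm L_\beta)$. Suppose either that $f=0$, or that $p\ge2$ and $\beta(p-1)\le1-n/q$. Then bounded weak solutions of (1) satisfy (3), with $C=C(n,p,q,\beta)$.*

*Proof.* By homogeneity, assume that the bracket in (3) is at most $1$. Fix $\bar q\in(n,q)$, so that $L^{q,\infty}\subset L^{\bar q}$ on bounded sets. By (F1), $\nabla u$ is uniformly bounded on $B_{3/4}$. It suffices to bound
$$r^{-\beta}\max_{\overline B_r(x)}|\nabla u-\nabla u(x)| \tag{14}$$
uniformly for $x\in B_{1/2}$ and $0<r\le\frac14$.

Suppose there is no such bound. Then for each large $j$ there are normalized $u_j,f_j$ and a point $x_j$ for which (14) exceeds $j$ at some radius. Let $r_j$ be the largest radius at which it equals $j$. The gradient bound forces $r_j\to0$. Put
$$\omega_j=jr_j^\beta,\qquad\xi_j=\frac{\nabla u_j(x_j)}{\omega_j},\qquad v_j(y)=\frac{u_j(x_j+r_jy)-u_j(x_j)}{r_j\omega_j}-\xi_j\cdot y .$$
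Then $v_j(0)=0$, and
$$\nabla v_j(0)=0,\qquad\max_{\overline B_1}|\nabla v_j|=1,\qquad\max_{\overline B_R}|\nabla v_j|\le R^\beta\quad\text{for }1\le R\le\frac1{4r_j}. \tag{15}$$
Moreover $-\Delta_p(v_j+\xi_j\cdot y)=\tilde f_j$, where $\tilde f_j(y)=r_j\omega_j^{1-p}f_j(x_j+r_jy)$. Either $\tilde f_j=0$, or
$$\|\tilde f_j\|_{L^{q,\infty}}\le j^{1-p}\,r_j^{\,1-n/q-\beta(p-1)}\to0 .$$
After passing to a subsequence, one of two cases occurs.

*Case 1: $\xi_j\to\xi$.* By (F1), a subsequence of $v_j$ converges in $C^1_{\rm loc}(\mathbb R^n)$ to some $v$. The function $v+\xi\cdot y$ is $p$-harmonic, and its gradient is $O(|y|^\beta)$. By $(\mathrm L_\beta)$, $v$ is affine. This contradicts the first two conditions in (15).

*Case 2: $|\xi_j|\to\infty$ and $\xi_j/|\xi_j|\to e$.* The vector fields
$$A_j(z)=|\xi_j|^{2-p}\big(|\xi_j+z|^{p-2}(\xi_j+z)-|\xi_j|^{p-2}\xi_j\big)$$
converge in $C^1_{\rm loc}$ to $z\mapsto(I+(p-2)e\otimes e)z$. Also
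$$-\operatorname{div}A_j(\nabla v_j)=|\xi_j|^{2-p}\tilde f_j\to0\quad\text{in }L^{\bar q}_{\rm loc}.$$
On each fixed ball, for large $j$, the difference quotients of $v_j$ are bounded solutions of uniformly elliptic linear equations. The right sides of these equations are divergences of fields bounded in $L^{\bar q}$. The De Giorgi–Nash estimate [GT, Theorem 8.24] gives a uniform local Hölder bound for $\nabla v_j$.

A subsequence of $v_j$ therefore converges in $C^1_{\rm loc}$ to an entire solution of $\Delta v+(p-2)D^2v[e]=0$. Its gradient grows sublinearly, so it is affine. This again contradicts (15). ∎

**Proof of Theorems 1–3.** Property $(\mathrm L_\beta)$ implies $(\mathrm L_{\beta'})$ for $\beta'\le\beta$. Theorem 1 and the estimate in Theorem 2 thus follow from Propositions 7 and 9. The estimate in Theorem 3 follows from Propositions 8 and 9.

For sharpness, let $\beta=(1-n/q)/(p-1)$ and $u=|x|^{1+\beta}$. Then $\Delta_pu$ is a constant multiple of $|x|^{-n/q}\in L^{q,\infty}(B_1)$, and $\nabla u$ is not Hölder continuous with any exponent larger than $\beta$. ∎
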